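\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\id}{\operatorname{id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nT}[1]{\|#1\|_{\T}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title[Pseudo-rotations at the $C^2$ threshold]
{Stability and Mixing of Disk Pseudo-Rotations at the $C^2$ Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

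\begin{document}
\begin{abstract}
We prove that an ergodic area-preserving $C^2$ disk pseudo-rotation with
rotation number $\alpha$ exists if and only if $\alpha$ is not of bounded
type. For $\alpha$ of Roth type, hence for almost every $\alpha$, we also
treat both sides of $C^2$. For each $\beta<1$ there are mixing $C^{1,\beta}$
pseudo-rotations arbitrarily close to the rotation, whereas every $C^r$
pseudo-rotation with $r>2$ is linearizable near its fixed point. Stability
at the endpoint comes from a square-function estimate for the derivative
cocycle. The examples come from random conjugations carried by rotation
towers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A disk pseudo-rotation has the same periodic orbits as an irrational
rotation, but it can be ergodic and even mixing. We ask how smooth such a
map can be once its rotation number is prescribed.

Our starting point is the work of Liu--Wang--Yu \cite{LWY} and Wang--Yu
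\cite{WY} below $C^2$. For almost every rotation number, \cite{LWY} gives
$C^{1,\beta}$ pseudo-rotations whose iterates stay away from the identity.
The paper \cite{WY} adds further $C^1$ examples and extends the non-Brjuno
rigidity theorem of Avila--Fayad--Le Calvez--Xu--Zhang \cite{AFLXZ} to
$C^{1,\beta}$. In all these examples the irregular behavior is confined to
one Denjoy circle, and almost every orbit is quasi-periodic. Regularity
$C^2$ excludes that particular mechanism, by Denjoy's theorem.

In class $C^\infty$, ergodic pseudo-rotations exist exactly for Liouville
rotation numbers. Fayad--Saprykina \cite{FS} proved existence, refining
Anosov--Katok \cite{AK}, and the converse is Herman's last geometric theorem
\cite{FK}. Wang--Yu--Zhou \cite{WYZ} recently obtained smooth mixing
examples for a class of Liouville numbers, which answers
\cite[Question (ii)]{WY}. For a typical rotation number, ergodicity is
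therefore a question of finite regularity. We show that the threshold is
$C^2$, and we decide the endpoint for every rotation number.

\subsection{Conventions and arithmetic}
Let $\D$ be the closed unit disk, $\T=\R/\Z$, and
$R_\alpha(z)=e^{2\pi i\alpha}z$. A \emph{pseudo-rotation} is an orientation-
and area-preserving homeomorphism of $\D$ with no periodic point except $0$.
Its rotation number is that of its boundary map. Ergodic properties refer
to normalized area. For noninteger $r$, $C^r$ is the H\"older class, and
$C^{1,1}$ means that the derivative is Lipschitz.

We call the continued-fraction denominators $q_k$ of $\alpha$ simply
\emph{denominators}, and write $\nT t$ for the distance from $t$ to $\Z$.
For $\tau\ge1$, we write $\alpha\in\mathrm{DC}(\tau)$ if
$\nT{k\alpha}\ge ck^{-\tau}$ for some $c>0$ and all $k\ge1$. The numbers in
$\mathrm{DC}(1)$ have \emph{bounded type}, and those in
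$\bigcap_{\tau>1}\mathrm{DC}(\tau)$ have \emph{Roth type}. Almost every
number has Roth type and does not have bounded type. The letters $c,C$
denote positive constants that may change from line to line.

\subsection{Main results}
The first theorem settles the class $C^2$.

\begin{theorem}\label{thm:C2}
Let $\alpha$ be irrational.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\alpha$ has bounded type, every $C^{1,1}$ pseudo-rotation with
rotation number $\alpha$ has arbitrarily small invariant neighborhoods of
$0$. In particular, it is not transitive.
\item Otherwise, there is a weakly mixing $C^2$ pseudo-rotation with
rotation number $\alpha$.
\end{enumerate}
\end{theorem}

The same arithmetic condition appears on the circle. There, $C^2$
diffeomorphisms of bounded type have an absolutely continuous invariant
measure \cite{He,KO}, and Hawkins--Schmidt \cite{HS} gave counterexamples
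for all other irrational rotation numbers.

Just below $C^2$, mixing occurs even for the golden mean.

\begin{theorem}\label{thm:mixing}
Let $\alpha$ have Roth type and let $0<\beta<1$. There are mixing
$C^{1,\beta}$ pseudo-rotations, equal to $R_\alpha$ on $\partial\D$, that
are arbitrarily $C^{1,\beta}$-close to $R_\alpha$.
\end{theorem}

These maps have zero topological entropy by Katok's theorem \cite{Ka}.
Above $C^2$ we prove a finitely differentiable form of the linearization
theorems of R\"ussmann \cite{Ru2} and Herman \cite{FK}.

\begin{theorem}\label{thm:lin}
Let $\alpha\in\mathrm{DC}(\tau)$ and $r>\tau+1$. Let $f$ be an
area-preserving $C^r$ map defined near a fixed point $0\in\R^2$ with
eigenvalues $e^{\pm2\pi i\alpha}$. If some neighborhood of $0$ contains no
other periodic orbit, then $f$ is $C^1$-conjugate to $R_\alpha$ near $0$.
\end{theorem}

This applies to every $C^r$ pseudo-rotation with rotation number $\alpha$
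(see \S\ref{sec:fixed}). The three theorems together give the following.

\begin{corollary}
Let $\alpha$ have Roth type and let $r\ge1$. An ergodic $C^r$
pseudo-rotation with rotation number $\alpha$ exists if and only if $r<2$,
or $r=2$ and $\alpha$ does not have bounded type. For almost every
$\alpha$, the condition is $r\le2$. The same holds with ``transitive'' or
``weakly mixing'' in place of ``ergodic''.
\end{corollary}

\begin{table}[htbp]
\caption{Transitive pseudo-rotations with prescribed rotation number.}
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Regularity & Rotation number & Conclusion\\
\midrule
$C^{1,\beta}$, $\beta<1$ & Roth type & Mixing examples (Theorem \ref{thm:mixing})\\
$C^{1,1}$ or $C^2$ & Bounded type & None (Theorem \ref{thm:C2})\\
$C^2$ & Not bounded type & Weakly mixing examples (Theorem \ref{thm:C2})\\
$C^r$, $r>\tau+1$ & $\mathrm{DC}(\tau)$ & None (Theorem \ref{thm:lin})\\
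$C^\infty$ & Liouville & Weakly mixing examples \cite{FS}\\
$C^\infty$ & A Liouville subclass & Mixing examples \cite{WYZ}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Two remaining questions}
Our arguments leave the following open.

\begin{question}\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For almost every $\alpha$, can the $C^2$ examples be made mixing?
\item What is the critical regularity when $\alpha$ is Diophantine but not
of Roth type?
\end{enumerate}
\end{question}

\subsection{Proofs and organization}
Part \ref{part:stab} proves the stability results. Theorem \ref{thm:lin}
uses Moser's smoothing method \cite{Mo} and R\"ussmann's small-divisor
estimate \cite{Ru1}. The Poincar\'e--Birkhoff theorem controls the resonant
terms without any further loss of derivatives. For Theorem \ref{thm:C2}(i)
we follow one orbit through all scales. Franks' theorem on returning disks
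keeps the return maps near translations, and a square-function estimate
bounds the derivatives in $L^6$. Square summability over scales also
underlies the circle results \cite{He,KO}. Here the cocycle is
noncommutative.

Part \ref{part:ex} constructs the examples as limits of conjugates of the
fixed rotation $R_\alpha$. Switching a conjugacy on and off gradually along
a tower is a device of \cite{LWY,WY}. Random conjugacies that are constant
on blocks of levels, and a random walk in the height variable, are used for
mixing in \cite{WYZ}. Random constructions of mixing go back to Ornstein
\cite{O}. We have no Liouville approximations at our disposal. Instead, we
maintain a supply of thin rectangles that the current conjugacy maps onto
near-squares, and we perturb only on those.

\part{Stability at and above $C^2$}\label{part:stab}

\section{Linearization above the threshold}

\subsection{Fixed-point theorems and rational approximation}\label{sec:fixed}
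We use three known facts.

\smallskip\noindent
(PB) \cite[Corollary 2]{Re}; see also \cite{LW}. Let
$D'\subset\operatorname{int}D$ be closed disks, strictly star-shaped about
$0$. Let $F:D\to\R^2$ be an orientation- and area-preserving embedding that
fixes $0$. Suppose that a lift of $F$ increases the polar angle along one of
$\partial D,\partial D'$ and decreases it along the other. Then $F$ has a
fixed point in $D\setminus D'$.

\smallskip\noindent
(F1) \cite[Theorem 2.1]{F1}. Let $G$ lift a nonwandering homeomorphism of the
open annulus that is isotopic to the identity and has no fixed point. Let
$U$ be a lift of an open disk, with $G(U)\cap U=\varnothing$. Call $U$
positively (negatively) \emph{returning} if $G^m(U)$ meets the $n$th deck
translate of $U$ for some $m>0$ and some $n>0$ (respectively $n<0$). Then
$G$ cannot have returning disks of both signs.

\smallskip\noindent
(F2) \cite{F1,F2}; see \cite{AFLXZ}. Blow up the fixed point of a $C^1$
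pseudo-rotation with rotation number $\alpha$. All orbits of the resulting
closed annulus have rotation number $\alpha$. Hence the convergence to
$\alpha$ is uniform, and $Df(0)$ is conjugate to $R_\alpha$ in
$\mathrm{SL}_2(\R)$.

\begin{lemma}\label{lem:farey}
Let $\alpha\in\mathrm{DC}(\tau)$ and $0<|\zeta|<1$. There is a fraction $p/q$
strictly between $\alpha$ and $\alpha+\zeta$ with
$q\le C|\zeta|^{-\tau/(\tau+1)}$.
\end{lemma}

\begin{proof}
Let $q\le q'$ be the denominators of the two Farey fractions of order $Q$
adjacent to $\alpha$. These fractions are at distance $1/(qq')\le2/(qQ)$,
and this distance is at least $cq^{-1-\tau}$. Thus $q\ge cQ^{1/\tau}$, and
both fractions lie within $CQ^{-1-1/\tau}$ of $\alpha$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Put $\lambda=e^{2\pi i\alpha}$ and $D_\rho=\{|z|\le\rho\}$. After a linear
change and a dilation, $Df(0)=\lambda$, the only periodic orbit in $D_3$ is
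$0$, and $\|f-\lambda z\|_{C^r(D_3)}$ is as small as we wish. Norms below
are supremum norms.

\step{1. Parameters.}
Fix $s\in(\tau+1,r)$. Given $N$, put $K=N^{1+\delta}$ and $M=K^{1+\delta}$.
Choose $\delta>0$ so small that, as $N\to\infty$,
\begin{equation}\label{eq:par}
\begin{gathered}
\Theta:=K^{-r}+N^{-2s}M^{\tau+1}=o(M^{-s}),\\
N^{-s}M^{\tau+1}\le N^{-\delta},\qquad N^{-s}M^{1+s\tau/(\tau+1)}=o(1).
\end{gathered}
\end{equation}
This is possible because the inequalities between exponents are strict at
$\delta=0$. Fix an integer $d\ge r/\delta$.

Suppose that $H$ is smooth on $D_\rho$, $1\le\rho\le2$, and that
\begin{equation}\label{eq:kam}
\begin{gathered}
H(0)=0,\qquad\|DH-I\|\le\tfrac1{10},\qquad
\|D^jH\|\le N^{j-1}\quad(2\le j\le d),\\
\|f\circ H-H\circ R_\alpha\|\le N^{-s}.
\end{gathered}
\end{equation}
For large $N$ we construct $H'$ with the last two bounds for $M$ in place of
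$N$. The radius decreases by $O(1/N)$ in the process. Write
$g=H^{-1}fH=\lambda z+e$, so that $\|e\|\le2N^{-s}$.

\step{2. The nonresonant part.}
Mollify $f$ at scale $1/K$, using a compactly supported kernel with enough
vanishing moments. The result $\tilde f$ satisfies
$\|\tilde f-f\|\le CK^{-r}$ and $\|D^j\tilde f\|\le CK^{j-1}$ for
$1\le j\le d$. The chain rule gives the same derivative bounds for
$H^{-1}\tilde fH$. Now mollify $H^{-1}\tilde fH-\lambda z$ at scale $1/M$ and
subtract the value at $0$. Since $(K/M)^d\le K^{-r}$, we obtain $u$ with
\[
u(0)=0,\qquad\|u-e\|\le CK^{-r},\qquad\|D^ju\|\le C_jN^{-s}M^j\quad(j\ge0).
\]
Put
\[
u_k(z)=\int_0^1e^{-2\pi i(k+1)t}u(e^{2\pi it}z)\,dt,\qquad
v=\sum_{k\ne0}\frac{u_k}{\lambda^{k+1}-\lambda}.
\]
Then $v(0)=0$ and $v(\lambda z)-\lambda v(z)=u(z)-u_0(z)$.

The points $k\alpha$, $|k|\le Q$, are $cQ^{-\tau}$-separated, so
$\sum_{0<|k|\le Q}\nT{k\alpha}^{-2}\le CQ^{2\tau}$. Parseval's identity
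gives, for every $l\ge0$,
\[
\sum_{|k|\ge Q}|D^ju_k(z)|^2\le C_{j,l}(N^{-s}M^j)^2(M/Q)^{2l}.
\]
Cauchy--Schwarz on dyadic blocks now yields
\begin{equation}\label{eq:v}
\|D^jv\|\le C_jN^{-s}M^{j+\tau}.
\end{equation}
Let $h=\id+v$, $H'=Hh$ and $g'=h^{-1}gh$. Both $g(h(z))$ and
$h(\lambda z+u_0(z))$ equal $\lambda z+v(\lambda z)+u_0(z)+O(\Theta)$. Since
$u_0$ commutes with rotations, we can write
\[
g'(z)=\lambda z\bigl(1+\xi(|z|)\bigr)+O(\Theta),\qquad
|\xi(\varrho)|+\varrho|\xi'(\varrho)|\le L:=CN^{-s}M.
\]

\step{3. The resonant part.}
We claim that $\varrho|\xi(\varrho)|\le M^{-s}/4$. The map $g'$ fixes $0$
and preserves a smooth area form, so every circle about $0$ meets its image.
Hence $|1+\xi(\varrho)|=1+O(\Theta/\varrho)$, and $g'$ changes $|z|$ by
$O(\Theta)$ everywhere.

Suppose that $W=\varrho|\xi(\varrho)|>M^{-s}/4$, and write
$2\pi\zeta=\arg(1+\xi(\varrho))$. As $\Theta=o(W)$, we have
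$|\zeta|\asymp W/\varrho\ge cM^{-s}$. Take $p/q$ between $\alpha$ and
$\alpha+\zeta/2$ from Lemma \ref{lem:farey}. By \eqref{eq:par}, $qL=o(1)$.
Thus $q\Theta=o(\Theta/L)$. This is $o(1/M)$, so $g'^q$ is defined on
$D_\varrho$. It is also $o(\varrho)$, since $\varrho\ge W/L$.

Along $q$ iterates starting on $\partial D_\varrho$, the function $\xi$
changes by $O(q\Theta L/\varrho)=o(|\zeta|)$. Each iterate therefore
advances the angle by $\alpha+\zeta+o(|\zeta|)$ turns. The total advance
minus $p$ has the sign of $\zeta$. On a very small circle it has the sign of
$q\alpha-p$, which is opposite, because $Dg'(0)$ has rotation number
$\alpha$.

Reparametrize each ray so that the invariant area form becomes standard.
Both circles remain strictly star-shaped, so (PB) gives a periodic orbit of
$f$ in $D_3\setminus\{0\}$. This contradiction proves the claim. It follows
that $\|fH'-H'R_\alpha\|\le M^{-s}$.

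\step{4. Convergence.}
By \eqref{eq:par} and \eqref{eq:v}, $\|D^jv\|\le CN^{-\delta}M^{j-1}$ for
$j\le d$. The chain rule gives $\|H'-H\|_{C^1}\le CN^{-\delta}$ and
$\|D^jH'\|=o(M^{j-1})$ for $2\le j\le d$. Start with $H=\id$, $\rho=2$ and
$N$ large. The losses of radius and the $C^1$ increments have small sums, so
\eqref{eq:kam} persists. The maps $H$ converge in $C^1(D_1)$ to a
conjugacy.
\end{proof}

\section{Stability at the $C^{1,1}$ endpoint}

In this section $\alpha$ has bounded type, and constants depend only on
$\alpha$. Put $\Lambda=\Z+\alpha\Z$ and
\[
\Lambda_q=\{j\alpha-k:0\le j<q\},\qquad
S_q=\{t=j\alpha-k:|j|\le q,\ |t|\le C_0/q\}.
\]
Fix $C_0$ so that, for all large $q$, the gaps of $\Lambda_q$ have lengths in
$[1/(C_0q),C_0/q]$ and $S_q$ contains a basis of $\Lambda$. Two consecutive
convergents provide such a basis.

\subsection{A square-function estimate}
Let $A$ be a $1$-periodic function with values in $\mathrm{SL}_2(\R)$. Write
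$A_J$ for its mean over an interval $J$, and $\bar A=A_{[0,1]}$. If all these
means are invertible, put
\[
\osc A=\sup_J\frac1{|J|}\int_J|A_J^{-1}A-I|.
\]

\begin{lemma}\label{lem:square}
There is $\epsilon_0>0$ with the following property. Let
$A,B:\T\to\mathrm{SL}_2(\R)$ be constant on the gaps of $\Lambda_q$, with
$|B|\le2$ and $\osc A+\|A-I\|_{L^6}\le\epsilon_0$. Suppose that, for some
$\kappa\le\epsilon_0$:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item neighboring values $A_1,A_2$ of $A$ satisfy
$|A_1^{-1}A_2-I|\le\kappa$;
\item $A(\theta+\alpha)=B(\theta)A(\theta)(I+E(\theta))$, where
$|E|\le\kappa$ and $E$ vanishes outside two arcs of length $C_0/q$;
\item the squares of the jumps of $B$ have sum at most $\kappa^2/q$.
\end{enumerate}
Then $\osc A+\|A-\bar A\|_{L^6}\le C\kappa$.
\end{lemma}

\begin{proof}
\step{1. First and second differences.}
The bound on $\osc A$ makes $\det A_J$ close to $1$, so
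$|A_J^{-1}|\le2|A_J|$. Means over nested intervals of comparable lengths
differ by a right factor $I+O(\epsilon_0)$. Hence
\begin{equation}\label{eq:nest}
|A_J^{-1}A_{J'}|\le2(|J|/|J'|)^{1/4}\qquad(J'\subset J).
\end{equation}
For $s\le1$ a power of $2$, let $A_s(\theta)=A_{[\theta,\theta+s]}$, and let
$\Delta$ be the difference operator with step $s$. Put
$Z=A_s^{-1}\Delta^2A_s$ and
\[
d_1(s)=\sup|A_s^{-1}\Delta A_s|,\quad d_2(s)=\sup|Z|,\quad
d_*(s)=\sum_{m\ge0}2^{-m/2}d_1(2^{-m}s).
\]
For functions of $s$, let $\|\cdot\|$ be the $\ell^2$ norm over
$1/q\le s\le1$. By (i), $d_1(s)\le C\kappa$ for $s\le2/q$. Therefore
$\|d_*\|\le C(\|d_1\|+\kappa)$. The identity
\[
A_{2s}(\theta+2s)-A_{2s}(\theta)
=(2\Delta+2\Delta^2+\tfrac12\Delta^3)A_s(\theta)
\]
gives $d_1(s)\le\frac34d_1(2s)+Cd_2(s)$. Since $d_1(1)=0$, we get
$\|d_1\|\le C\|d_2\|$.

Let $J'$ arise from $[\theta+is,\theta+(i+1)s]$, $0\le i\le3$, by $m$
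bisections. By \eqref{eq:nest},
\[
|A_s(\theta)^{-1}A_{J'}-I|\le C\sum_{l\le m}2^{l/4}d_1(2^{-l}s)
\le C2^{3m/4}d_*(s).
\]
Expanding $h/s\in[0,1]$ in base $2$, we obtain
\begin{equation}\label{eq:prim}
\Bigl|\int_{is}^{is+h}\bigl(A_s(\theta)^{-1}A(\theta+t)-I\bigr)\,dt\Bigr|
\le Cs(h/s)^{1/4}d_*(s).
\end{equation}
In particular,
\begin{equation}\label{eq:Zmod}
|Z(\theta+h)-Z(\theta)|\le C(h/s)^{1/4}d_*(s).
\end{equation}

\step{2. Affine approximation of $B$.}
Let $v_J$ be the oscillation of $B$ on $J$, and let $\delta_J$ be its uniform
distance on $J$ from the affine functions. For $s\ge1/q$, sum over
$J=[is,(i+4)s]$, $0\le i<1/s$. We claim that
\begin{equation}\label{eq:beta}
\sum v_J^2\le Cs\kappa^2,\qquad
\sum\delta_J^2=s\gamma(s)^2\quad\text{with}\quad\|\gamma\|\le C\kappa.
\end{equation}
The first bound follows from (iii) and Cauchy--Schwarz. The second is a
standard estimate for Jones' numbers \cite{J}, proved as follows.

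Replace $B$ by its piecewise linear interpolant. This changes $\gamma(s)$ by
at most $C\kappa(qs)^{-1/2}$, and now $\|B'\|_{L^2}\le C\kappa$. Split $B$
into dyadic Fourier blocks $B_N$. For $N\le1/s$ use
$\delta_J(B_N)^2\le Cs^3\int_J|B_N''|^2$. For $N>1/s$ use
$\sup_J|B_N|^2\le C\int_J(N|B_N|^2+N^{-1}|B_N'|^2)$. Then
\[
\gamma(s)\le C\sum_N\min\{sN,(sN)^{-1/2}\}\|B_N'\|_{L^2},
\]
and Young's inequality gives \eqref{eq:beta}.

\step{3. Almost invariance of $Z$.}
We have $\Delta^2A_s(\theta)=\int k(t)A(\theta+t)\,dt$, where $sk$ takes the
values $1,-2,1$ on the thirds of $[0,3s]$. This kernel annihilates affine
functions. Integration by parts and \eqref{eq:prim} give
\[
\Bigl|A_s(\theta)^{-1}\int k(t)\,t\,A(\theta+t)\,dt\Bigr|\le Csd_*(s).
\]
On $J=[\theta,\theta+3s]$, write $B(\theta+t)=B(\theta)+tb+O(\delta_J)$ with
$s|b|\le Cv_J$. Let $e_J=\kappa(qs)^{-1/2}$ if $J$ meets the two arcs in
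(ii), and let $e_J=0$ otherwise. Note that
$|A_J|^2v_J\le Cs^{-1/3}\kappa s^{1/2}$ is small. From (ii) and
\eqref{eq:nest},
\begin{align*}
A_s(\theta+\alpha)&=B(\theta)A_s(\theta)\bigl[I+O(|A_J|^2v_J+e_J)\bigr],\\
\Delta^2A_s(\theta+\alpha)&=B(\theta)A_s(\theta)
\bigl[Z(\theta)+O\bigl(|A_J|^2(v_Jd_*(s)+\delta_J)+e_J\bigr)\bigr].
\end{align*}
Since $|Z|\le Cd_1(s)$, it follows that
\[
|Z(\theta+\alpha)-Z(\theta)|\le C|A_J|^2(v_Jd_*(s)+\delta_J)+Ce_J.
\]

Let $L\ge1$. An orbit segment of length $CL/s$ is $s/L$-dense. The
corresponding translates of $J$ overlap at most $CL$ times, so
$\sum|A_J|^4\le CL/s$ over them. Sum the last inequality along the orbit,
using Cauchy--Schwarz and \eqref{eq:beta}, and then apply \eqref{eq:Zmod}.
Any two values of $Z$ differ by at most
\[
CL\bigl(\kappa d_*(s)+\gamma(s)+\kappa(qs)^{-1/2}\bigr)+CL^{-1/4}d_*(s).
\]
Now $\int_\T A_sZ=0$, while $\int_\T A_s=\bar A$ is close to $I$. Hence
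$d_2(s)$ obeys the same bound, with a larger $C$. Step 1 gives
\[
\|d_1\|\le CL\kappa+C(L\kappa+L^{-1/4})(\|d_1\|+\kappa).
\]
Choosing $L$ large and then $\epsilon_0$ small, we obtain
$\|d_1\|\le C\kappa$.

\step{4. Moments.}
Let $|J|\le1$ be a power of $2$. The means of $A_J^{-1}A$ over the successive
bisections of $J$ form a martingale $M_m$, with $M_0=I$ and
$|M_{m+1}-M_m|\le Cd_1(2^{-m-1}|J|)|M_m|$. Stop at intervals of length about
$1/q$. Burkholder's inequality, for normalized length on $J$, gives
\[
\max_m\|M_m-I\|_{L^6}\le C\kappa\max_m\|M_m\|_{L^6}.
\]
So the left side is at most $C\kappa$. By (i), $A_J^{-1}A$ differs from the
last $M_m$ by a right factor $I+O(\kappa)$. Thus
$\|A_J^{-1}A-I\|_{L^6}\le C\kappa$. For other intervals, use an enclosing
interval of comparable length, or periodicity.
\end{proof}

\subsection{Return maps at successive scales}
Let $f$ be a $C^{1,1}$ pseudo-rotation with rotation number $\alpha$. Make a
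linear change so that $Df(0)=R_\alpha$. Use coordinates
$z=\varrho\sqrt y\,e^{2\pi ix}$ on the universal cover of the punctured disk.
The lift with rotation number $\alpha$ is again called $f$. On
$\R\times[1,3]$ it is within $\omega$ of the translation by $(\alpha,0)$ in
$C^{1,1}$, where $\omega\to0$ as $\varrho\to0$. The formula
\[
f_t=f^j-(k,0),\qquad t=j\alpha-k,
\]
defines an action of $\Lambda$ on the cover.

\begin{lemma}\label{lem:order}
Let $s,t\in\Lambda$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\sigma_s,\sigma_t$ are paths from a point $p$ to $f_sp,f_tp$, then
the loop $\sigma_s+f_s\sigma_t-f_t\sigma_s-\sigma_t$ has zero signed area.
\item Suppose that $s,t$ are positive and rationally independent. If a
relatively compact open disk $U$ is disjoint from $f_sU$ and $f_tU$, then it
is disjoint from $f_{ms+nt}U$ for all $m,n\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
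(i) We have $f^*(y\,dx)-y\,dx=dS$ with $S$ periodic in $x$. Let $j,j'$ be the
exponents of $f$ in $f_s,f_t$, and let $S_j$ denote Birkhoff sums. The
integral of $y\,dx$ over the loop is
$S_j(f^{j'}p)-S_j(p)-S_{j'}(f^jp)+S_{j'}(p)=0$.

(ii) By (F2), $f_t$ has uniform drift $t$ on the closed blown-up strip. The
quotient by $f_t$ is therefore a compact annulus. On its interior, $f_s$
preserves a finite area and has no fixed point. By Brouwer's theorem on free
disks, $U$ projects injectively. Recurrence and the positivity of $s/t$ make
$U$ positively returning. By (F1), it is not negatively returning.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C2}(i)]
Fix $p=(0,2)$ and a small $\epsilon>0$. Let $[\theta]_q$ be the largest point
of $\Lambda_q$ not exceeding $\theta$. Say that $q$ is \emph{good} if there
is $A_0\in\mathrm{SL}_2(\R)$ such that:
\begin{enumerate}[label=(\alph*)]
\item $|f_tp-p-(t,0)|\le\epsilon$ for $t\in\Lambda_q$;
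\item $A(\theta)=Df_{[\theta]_q}(p)A_0$ satisfies
$\osc A+\|A-I\|_{L^6}\le\epsilon$;
\item for $t\in S_q$, in the chart $w\mapsto p+A_0w/q$, the $1$-jet of $f_t$
at $0$ is within $\epsilon$ of that of the translation by $(qt,0)$.
\end{enumerate}
We claim that, for a suitable integer $K$, if $q$ is good and large and
$\omega$ is small, then $q'=Kq$ is good. Suppose that this fails along a
sequence with $q\to\infty$ and $\omega\to0$. The notation $o(1)$ refers to
this sequence. Constants in $O(\cdot)$ do not depend on $K$ or $\epsilon$.

\step{1. Distortion.}
Put $A_j=Df^j(p)A_0$. By (b), $\sum_{j\le q}|A_j|^6\le Cq$. Read $f$ in the
charts $w\mapsto f^jp+A_jw/q$. Each step is defined for $|w|\le\sqrt q$ and
is tangent to the identity at $0$. Its derivative has Lipschitz constant at
most $C\omega|A_j|^3/q$, and these constants sum to $O(\omega)$. Hence,
uniformly for $0\le j\le q$,
\begin{equation}\label{eq:dist}
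f^j(p+A_0w/q)=f^jp+A_j\bigl(w+o(1)\bigr)/q,
\end{equation}
where the error tends to zero in $C^1$ on bounded sets.

\step{2. The limiting action is a flow.}
Choose a basis $t_1,t_2\in S_q$. Along a subsequence, $qt_1\to a$ and
$qt_2\to b$, with $|a|,|b|\asymp1$. By (c) and \eqref{eq:dist}, we may also
assume that $f_{t_1},f_{t_2}$ converge in the chart to commuting
area-preserving affine maps. Take their principal logarithms and write them
as $\exp(aX)$ and $\exp(bY)$. Then $X,Y$ are commuting divergence-free affine
fields, with coefficients within $O(\epsilon)$ of those of the field
$(1,0)$.

The function $\det(X,Y)$ is constant. The parallelogram
$\exp(sX+tY)(0)$, with $s$ between $0$ and $a$ and $t$ between $0$ and $b$,
has signed area $ab\det(X,Y)$. This vanishes by Lemma \ref{lem:order}(i). So,
for each $w$ near $0$, there is $\mu$ such that $Y=\mu X$ along the flow line
of $w$. In the limit, the element $(m,n)\in\Z^2$ moves $w$ along that line
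for the time $\rho'(m,n)=ma+n\mu b$. Put $\rho(m,n)=ma+nb$.

Suppose that $\mu\ne1$. Then there are lattice vectors $v_1,v_2$ with
$\rho(v_1),\rho(v_2)>0$ and $\rho'(v_1)>0>\rho'(v_2)$. We can choose them
outside the stabilizer of $w$, which is a proper subgroup. Both then move a
small closed disk about $w$ off itself. But $\rho'(mv_1+nv_2)$ can be made
arbitrarily small with $m,n\ge1$, and this element then sends $w$ into the
interior of the disk. These conditions are open, so they contradict
Lemma \ref{lem:order}(ii) far along the sequence. Hence $\mu=1$, and $Y=X$.

Every $t=j\alpha-k$ with $|j|\le q'$ and $|t|\le C_0/q$ is a word of bounded
length in $t_1,t_2$. For such $t$ we conclude that, in the chart,
\begin{equation}\label{eq:flow}
f_t=\exp(qtX)+o(1)\quad\text{in $C^1$ on bounded sets.}
\end{equation}

\step{3. The next scale.}
Put $\tilde A(\theta)=Df_{[\theta]_{q'}}(p)A_0$. Apply \eqref{eq:flow} to
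$t=[\theta]_{q'}-[\theta]_q$, and then apply \eqref{eq:dist}. This gives
$\tilde A=A(I+O(\epsilon))$ pointwise. Thus
$\osc\tilde A+\|\tilde A-I\|_{L^6}\le C\epsilon\le\epsilon_0$. The new orbit
points lie within $o(1)$ of the old ones, so \eqref{eq:dist} also holds with
$q'$ in place of $q$.

Let $\kappa=\epsilon/K$ and $v=X(0)$. For $0\ne t\in S_{q'}$ we have
$|qt|\asymp1/K$. So \eqref{eq:flow} gives
\[
Df_t(p)A_0=A_0(I+O(\kappa)),\qquad f_tp=p+tA_0(v+O(\kappa)).
\]
Consecutive points $t<t'$ of $\Lambda_{q'}$ differ by an element of
$S_{q'}$. Therefore
\begin{equation}\label{eq:chord}
\tilde A(t')=\tilde A(t)(I+O(\kappa)),\qquad
f_{t'}p-f_tp=(t'-t)\tilde A(t)(v+O(\kappa)).
\end{equation}
Let $B(\theta)=Df(f_{[\theta]_{q'}}p)$. Its jumps are
$O(\omega|\tilde A|/q')$. Moreover,
$[\theta+\alpha]_{q'}-[\theta]_{q'}-\alpha$ belongs to $S_{q'}$ and vanishes
outside two arcs of length $C_0/q'$. Thus Lemma \ref{lem:square} applies to
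$\tilde A,B$ with $C\kappa$ in place of $\kappa$. Writing $P$ for the mean of
$\tilde A$, we get
\[
\osc\tilde A+\|\tilde A-P\|_{L^6}\le C\kappa,\qquad\det P=1+O(\kappa).
\]

Summing \eqref{eq:chord} over one period gives $Pv=(1,0)+O(\kappa)$. Replace
$A_0$ by $A_0P^{-1}\sqrt{\det P}$. Then (b) and (c) hold for $q'$ with
$C\kappa$ in place of $\epsilon$. So does (a), by summing \eqref{eq:chord}
over part of a period. If $K\ge C$, then $q'$ is good. This contradiction
proves the claim.

\step{4. The invariant curve.}
Any fixed $q_0$ is good, with $A_0=I$, once $\omega$ is small. For $q_0$ large
and $\omega$ small, all $q=K^nq_0$ are therefore good. By (b), (c) and
\eqref{eq:dist},
\[
|f_{t'}p-f_tp|\le C\int_t^{t'}|A|\le C|t'-t|^{5/6}
\qquad(t,t'\in\Lambda_q,\ 0\le t'-t\le1).
\]
So $t\mapsto f_tp$ extends continuously to $\R$. Its projection is an
invariant loop of diameter $O(\varrho)$ that winds once around $0$. The
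complementary component containing $0$ is an invariant open set, and
$\varrho$ can be taken arbitrarily small.
\end{proof}

\part{Mixing and weak mixing up to $C^2$}\label{part:ex}

\section{Patterns, gates and rotation towers}\label{sec:towers}

We use the coordinates $z=\sqrt y\,e^{2\pi ix}$ on $\D$, in which normalized
area is $dx\,dy$. Put $R=R_\alpha$. The twist $T(x,y)=(x+y,y)$ is a smooth
area-preserving map of $\D$. It commutes with $R$ and fixes $\partial\D$
pointwise.

\begin{lemma}\label{lem:limit}
Let $H_n$ be area-preserving homeomorphisms of $\D$ that fix $0$ and every
boundary point. If $H_nRH_n^{-1}$ converges uniformly to a homeomorphism $f$,
then $f$ is a pseudo-rotation with rotation number $\alpha$.
\end{lemma}

\begin{proof}
Normalize all lifts to be the translation by $\alpha$ on $y=1$. Suppose that
$z\ne0$ is periodic for $f$. Choose $p/q$ strictly between $\alpha$ and the
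rotation number of $z$. For the lift $\tilde f^q-(p,0)$, a small disk about
$z$ and a small open half-disk at the boundary are returning with opposite
signs. This persists for $H_nR^qH_n^{-1}$ when $n$ is large, contrary to
(F1).
\end{proof}

\subsection{Two local models}
A \emph{pattern of size $\Gamma$} is an isotopy $(\phi^t)_{0\le t\le1}$ of
$[-\frac12,\frac12]^2$ starting at the identity. It is generated by
time-dependent smooth divergence-free fields, compactly supported in the
interior and of $C^2$ norm at most $\Gamma$. We transplant patterns to other
rectangles by diagonal affine maps.

Let $S=[-\frac18,\frac18]^2$. Fix a pattern whose final map $\mathsf h$ is a
linear horseshoe on $S$. That is, $\mathsf h$ sends two disjoint vertical
strips of $S$ onto two disjoint horizontal strips of $S$, with linear part
$\diag(4,\frac14)$. To obtain it, move the two strips by affine isotopies
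that keep them disjoint, and cut off the Hamiltonians. The iterate
$\mathsf h^t$ is affine on each of $2^t$ vertical strips of $S$ of width
$4^{-t-1}$.

\begin{lemma}\label{lem:squeeze}
For $\lambda\ge4$ and $n\ge3$, there is a pattern of size $Cn^C\log\lambda$
with the following property. Its final map is affine, with linear part
$\diag(\lambda,1/\lambda)$, on each of at least $\sqrt\lambda/4$ disjoint
rectangles $E\times[-\frac12+n^{-3},\frac12-n^{-3}]$ with $|E|=1/(4\lambda)$.
\end{lemma}

\begin{proof}
Write $\lambda=4^t\mu$ with $t\ge0$ an integer and $4\le\mu<16$. Cut off the
Hamiltonian $xy$ within $n^{-3}$ of the boundary, and run its flow for time
$\log\mu$. This maps $\{|x|\le1/(8\mu),\ |y|\le\frac12-n^{-3}\}$ into $S$ by
$\diag(\mu,1/\mu)$. Follow it by $t$ copies of the horseshoe pattern, and
rescale time.
\end{proof}

\begin{lemma}\label{lem:random}
For large $n$, there is a random pattern of size $n^C$ such that
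$\|\E(u\circ\phi^1)-\int u\|_{L^1}\le Cn^{-4}$ for every measurable $u$ with
$|u|\le1$.
\end{lemma}

\begin{proof}
Let $p=2n^4$. The domain $\{(2x)^p+(2y)^p<1\}$ has area $1-O(n^{-4})$. Let
$r=\varrho(\vartheta)$ be the polar equation of its boundary. The functions
\[
s=\int_0^\vartheta\varrho^2\Big/\int_0^{2\pi}\varrho^2,\qquad
t=r^2/\varrho(\vartheta)^2
\]
serve as longitude and height. They identify the punctured domain with the
sphere minus its poles, and they preserve normalized area. For
$n^{-8}\le t\le1-n^{-8}$, the derivatives of this identification and of its
inverse, up to any fixed order, are bounded by powers of $n$.

Choose a Haar-random rotation of the sphere. Write it as the time-one map of
a rotation flow with angle at most $\pi$. Multiply the Hamiltonian by a
cutoff in $t$ that is supported in the above range and equals one on
$[2n^{-8},1-2n^{-8}]$. Trajectories that avoid the two polar caps are
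unchanged, and the others start in a set of area $O(n^{-4})$. Since a random
rotation sends each point to a uniformly distributed one, the lemma follows.
\end{proof}

\subsection{Inserting a pattern in a tower}
Let $H$ be a smooth area-preserving diffeomorphism of $\D$, and fix an
integer $i\ge0$. In the construction, $i$ is the number of twists applied so
far.

\begin{definition}
A rectangle is an \emph{$\ell$-gate} of $H$ if $T^{-i}H$ has the form
$(x,y)\mapsto(\ell x+c,\ y/\ell+c')$ on it.
\end{definition}

A \emph{tower} is a family of rectangles $R^jQ$, $0\le j<h$, with disjoint
interiors. Suppose that $2m$ chosen levels are $\ell$-gates. Start from
$t_{-1}=0$. Let $t_j$ increase by $1/m$ at each of the first $m$ chosen
levels, decrease by $1/m$ at each of the last $m$, and stay constant
elsewhere. To \emph{insert} a pattern is to let $g$ be the transplant of
$\phi^{t_j}$ on $R^jQ$, and the identity off the tower.

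\begin{lemma}\label{lem:cost}
Suppose that $i\le n$ and that $H$ preserves $\{y\ge1/(2n)\}$. Take towers in
this set with disjoint interiors, whose bases $X\times Y$ satisfy
\[
a_-\le\ell|X|\le a_+,\qquad a_-\le|Y|/\ell\le a_+,\qquad a_+\le1.
\]
Insert patterns of size $\Gamma\le ma_-/a_+$, each using $2m$ $\ell$-gates.
Then $(Hg)R(Hg)^{-1}=s\circ HRH^{-1}$, where
\[
\|s-\id\|_{C^{1+\beta}}\le\frac{Cn^C\,\Gamma a_+}{m\,a_-^{1+\beta}}
\qquad(0<\beta\le1).
\]
\end{lemma}

\begin{proof}
The map $g$ is the identity on all top levels. Hence $gRg^{-1}R^{-1}$ equals
$\phi^{t_j}(\phi^{t_{j-1}})^{-1}$ on level $j$ and is the identity
elsewhere. It is supported in the chosen gates. On the unit square, each such
step is $C\Gamma/m$-close to the identity in $C^2$.

The map $T^{-i}H$ carries a gate to a rectangle with sides in $[a_-,a_+]$. On
that rectangle, the $k$th derivative of the step minus the identity is at
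most $C\Gamma a_+/(ma_-^k)$, for $k\le2$. Conjugation by $T^i$ and passage to
Cartesian coordinates cost a factor $Cn^C$. The supports are disjoint, so
these bounds hold for $s-\id$ on $\D$. Interpolate between $k=1$ and $k=2$.
\end{proof}

We call $\|s-\id\|_{C^{1+\beta}}$ the \emph{cost} of the insertion. In our
applications the displayed bound is small, which also ensures that
$\Gamma\le ma_-/a_+$. If successive costs have a small sum, the maps
$s_n\cdots s_{n_0}R$ converge in $C^{1+\beta}$ to a diffeomorphism close
to $R$.

\subsection{One stage of the construction}
Let $N_n$, $n\ge n_0$, be denominators, with $n_0$ large and
$N_{n_0}\ge n_0^{10}$. Assume that
\begin{equation}\label{eq:adm}
[\,n^{10}N_n,\ n^{-10}N_{n+1}\,]\ \text{ contains a denominator.}
\end{equation}
Let $h_n=\lfloor N_n/n^4\rfloor$, and let $b_n$ be the largest power of $2$
not exceeding $n^{-9}/N_n$.

We recall two facts about rotations. An orbit segment whose length is a
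denominator $q$ meets an arc $E$ at least $q|E|-2$ times. If $N_n=q_k$, the
circle is tiled by two towers of arcs, of heights $q_k$ and $q_{k-1}$. Both
bases are shorter than $1/N_n$, and the first is longer than $1/(2N_n)$.

Stage $n$ starts with a conjugacy $H_n$, which may be random.

\begin{definition}
An interval $Y$ is \emph{$\ell$-served with strength $\mathfrak a$} at stage
$n$ if the following holds for every arc $X$ with $|X|\le b_n$. At least
$\mathfrak a/(\ell b_n)$ of the rectangles $R^j(X\times Y)$, $0\le j<h_n$,
are $\ell$-gates of $H_n$ for all outcomes of the random choices.
\end{definition}

This property passes to subintervals of $Y$, and it applies to any $h_n$
consecutive iterates. We insert patterns using
$m=\lceil\mathfrak a/(\ell b_n)\rceil$ such gates among the first $h_n$
levels of a tower, and $m$ among the last $h_n$. The choice of gates is
therefore deterministic.

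\step{Layers.}
A stage uses a range $J=[\epsilon,1-\epsilon]$ and a step $\eta$. Here
$\epsilon,\eta$ are powers of $2$, with $1/n\le\epsilon\le1/4$ and
$b_n/4\le\eta\le\epsilon$. The \emph{layers} are the intervals
$Y_j=[j\eta,(j+2)\eta]\subset J$. Let $Y_{j,n}$ be the $\eta/n$-neighborhood
of $Y_j$. Put
\[
\ell_n=(4\eta/b_n)^{1/2},\qquad a_n=\ell_nb_n=4\eta/\ell_n,\qquad
\lambda_n=(b_n/b_{n+1})^{1/2}.
\]
We assume that every $Y_{j,n}$ is $\ell_n$-served with strength
$\mathfrak a_n$.

\step{Reserved columns.}
Let $h'=\lfloor h_{n+1}/4\rfloor$ and $L=5(n+1)^4$, so that
$Lh'\ge N_{n+1}$. In the base of the tower of height $N_n$, reserve an arc of
length $8Lb_n$. Divide it into $4L$ equal slots, indexed by a color in
$\{0,1,2,*\}$ and by $0\le l<L$. By \eqref{eq:adm}, each slot of index $l$
contains a \emph{column}
\[
[0,b_n]+j_l\alpha\qquad\text{with}\qquad lh'\le j_l<(l+1)h'.
\]
For every column $X$ of color $j\bmod3$, insert the pattern of Lemma
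\ref{lem:squeeze}, with $\lambda=\lambda_n$, in the tower of height $N_n$
over $X\times Y_{j,n}$. These towers are disjoint. Nothing is inserted over
the columns of color $*$. The whole reserved region has area $O(n^{-5})$.

\step{Random towers.}
Choose a width $w_n\le b_n$ and a partition $\mathcal Y_n$ of $J$, of one of
the following kinds.
\begin{itemize}
\item At an \emph{even} or \emph{odd stage}, cut $J$ at the even or odd
multiples of $\eta$. Each piece lies in a layer, and we use $\ell_n$-gates.
\item At a \emph{square stage}, $w_n\le\eta$ is a power of $2$, and we cut
$J$ into intervals of length $w_n$. These must be $1$-served, and we use
$1$-gates.
\end{itemize}
Cut each base of length at least $w_n$ into equal arcs of length between
$w_n/2$ and $w_n$. This induces a partition $\mathcal X_n$ of $\T$. For each
of these arcs $X$ that misses the reserved arc, and each $Y\in\mathcal Y_n$,
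insert an independent pattern from Lemma \ref{lem:random} in the tower over
$X\times Y$. Omit the towers of height less than $2h_n$.

\smallskip
Let $g_n$ be the result of all these insertions. The maps $g_n$ of different
stages are independent. Let $P_n$ be conditional expectation on
$\mathcal X_n\times\mathcal Y_n$ inside $\T\times J$, and the identity
outside. The reserved region, the omitted or uncut towers, and the first and
last $h_n$ levels have total area $O(n^{-4})$. Lemma \ref{lem:random}
therefore gives
\begin{equation}\label{eq:avg}
\|\E(u\circ g_n)-P_nu\|_2\le Cn^{-2}\qquad(|u|\le1).
\end{equation}

\begin{proposition}\label{prop:serve}
For $H_{n+1}=H_ng_n$, every $Y_{j,n+1}$ is $\lambda_n\ell_n$-served at stage
$n+1$ with strength $\mathfrak a_n\sqrt{\lambda_n}\,n^{-10}$.

Suppose also that all intervals of length at most $b_n$ are $1$-served with
strength $\mathfrak b_n$. Then all intervals of length at most $b_{n+1}$ are
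$1$-served at stage $n+1$ with strength $\mathfrak b_nn^{-10}$. This remains
true for $H_{n+1}=H_ng_nT$, with $i$ increased by one.
\end{proposition}

\begin{proof}
Fix a color. Take $\nu$ disjoint intervals in $[0,b_n]$, each of length
$\omega\ge10/N_{n+1}$, and copy them into all columns of that color. Let
$|X|\le2b_{n+1}$. As $j$ runs through $[0,2h')$ and $l$ through $[0,L)$, the
difference $j-j_l$ covers at least $N_{n+1}$ consecutive integers. So
$X+j\alpha$ lies inside one of the copies for at least $\nu\omega N_{n+1}/2$
values of $j<2h'$. After each such time, the orbit climbs the tower over that
column. These passages are disjoint and end before time $h_{n+1}$.

For a layer, use the intervals of Lemma \ref{lem:squeeze}. Then
$\nu\ge\sqrt{\lambda_n}/4$ and $\omega=b_n/(4\lambda_n)$, and
$\omega\ge10/N_{n+1}$ by \eqref{eq:adm}. Each passage meets at least
$\mathfrak a_n/(\ell_nb_n)$ old gates at levels in $[h_n,2h_n)$. There $g_n$
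is the final map of the pattern. The relative margin of $Y_{j,n+1}$ in
$Y_{j,n}$ exceeds $n^{-3}$, so each of these visits gives a
$\lambda_n\ell_n$-gate of $H_ng_n$. The resulting strength is at least
\[
\mathfrak a_n\sqrt{\lambda_n}\,N_{n+1}b_{n+1}/32
\ge\mathfrak a_n\sqrt{\lambda_n}\,n^{-10}.
\]

For the second assertion, use the color $*$, with $\nu=1$ and $\omega=b_n$.
When the twist is applied, note that $T(X\times Y)\subset X'\times Y$ with
$|X'|\le2b_{n+1}$, and that $T$ conjugates translations to translations.
\end{proof}

Finally, on $\T\times J$ each $P_n$ is a tensor product of a horizontal and a
vertical conditional expectation. Let $V$ and $V'$ be the vertical factors at
even and odd stages. They absorb the vertical factors of square stages. They
are orthogonal projections of finite rank whose ranges meet only in the
constants. Hence
\begin{equation}\label{eq:walk}
(V'V)^k\longrightarrow\text{the mean over }J
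\quad\text{in operator norm, as }k\to\infty.
\end{equation}

\section{Mixing below $C^2$}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
\step{1. The schedule.}
Put $\sigma=(1-\beta)/30$. Let $N_n$ be the first denominator exceeding
$\exp((1+\sigma)^n)$. Since $\alpha$ has Roth type,
$N_{n+1}=N_n^{1+\sigma+o(1)}$, and \eqref{eq:adm} holds for large $n$. All
terms $o(1)$ below are uniform in the remaining choices.

Start with $H_{n_0}=\id$. Group the stages into cycles $n_i\le n<n_{i+1}$,
$i\ge0$. In cycle $i$, let $\eta=b_{n_i}/4$, and let $\epsilon$ be the
largest power of $2$ not exceeding $1/(i+4)$. The cycle consists of $k_i\ge1$
repetitions of the four stages
\[
\text{square, even, square, odd.}
\]
Choose $k_i$ so that the error in \eqref{eq:walk} is at most $1/(i+1)$. Let
$w_n$ be the largest power of $2$ not exceeding
\[
N_n^{-1-2\sigma}\ \text{ at square stages},\qquad
N_n^{-1-5\sigma}\ \text{ at the others}.
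\]
Put $H_{n+1}=H_ng_nT_n$, where $T_n=T$ at the last stage of a cycle and
$T_n=\id$ otherwise.

Initially, all intervals are $1$-served with strength
$h_{n_0}b_{n_0}\ge n_0^{-14}$. At the start of any cycle, $\ell_n=1$ and
$|Y_{j,n}|\le b_n$, so the $1$-gates serve the new layers. By Proposition
\ref{prop:serve}, all required gates exist, with strengths at least
$n^{-11n}=N_n^{-o(1)}$.

\step{2. Convergence.}
All patterns have size $N_n^{o(1)}$. For insertions through $\ell_n$-gates we
have $m\ge N_n^{-o(1)}/a_n$. We may take $a_+=a_n\le N_n^{-1/2}$ and
$a_-=a_nN_n^{-5\sigma}$. By Lemma \ref{lem:cost}, the cost is at most
\[
a_n^{1-\beta}N_n^{10\sigma+o(1)}\le N_n^{-5\sigma+o(1)}.
\]
For the random towers of a square stage, $m\ge N_n^{1-o(1)}$ and
$a_\pm\asymp w_n$. Their cost is at most $N_n^{\beta-1+2\sigma+o(1)}$.

The total cost tends to zero as $n_0\to\infty$. So, for every outcome,
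$f_n=H_nRH_n^{-1}$ converges in $C^{1,\beta}$ to a map $f$ as close to $R$ as
we wish. By Lemma \ref{lem:limit}, $f$ is a pseudo-rotation. We show that it
is almost surely mixing.

\step{3. Averages over cells.}
Fix a continuous real function $\varphi$ with $|\varphi|\le1$ and
$\int\varphi=0$. Put
\[
u_n=\varphi\circ H_n,\qquad F_n=P_nu_n,\qquad U=u_n\circ g_n.
\]
Let $\bar U$ be the expectation of $U$ over stage $n$ alone. By
\eqref{eq:avg}, $\|\bar U-F_n\|_2\le Cn^{-2}$.

Let $Q$ be a cell of $\mathcal X_{n+1}\times\mathcal Y_{n+1}$. We claim that
each random tower of stage $n$ covers at most the fraction $N_n^{-\sigma}$ of
$T_nQ$. The levels of such a tower are at least $1/(3N_n)$ apart, so $T_nQ$
meets at most one of them. If stage $n$ is square, then $Q$ has height at
least $\eta\ge b_n/4$, and the fraction is at most $4w_n/b_n$. Otherwise
stage $n+1$ is square, and horizontal slices show that the fraction is at
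most $2w_n/w_{n+1}=N_n^{-2\sigma+2\sigma^2+o(1)}$. This proves the claim.

The function $U-\bar U$ vanishes outside the random towers. Its restrictions
to distinct towers are independent and centered. The claim therefore gives
\[
\E\bigl\|P_{n+1}\bigl((U-\bar U)\circ T_n\bigr)\bigr\|_2^2\le4N_n^{-\sigma}.
\]
By the Borel--Cantelli lemma, almost surely, for all large $n$,
\begin{equation}\label{eq:rec}
\|F_{n+1}-P_{n+1}(F_n\circ T_n)\|_2\le Cn^{-2}.
\end{equation}

Iterate \eqref{eq:rec} through cycle $i$ and use \eqref{eq:walk}. With errors
in $L^2$, we find that as $i\to\infty$,
\[
F_{n_{i+1}-1}(x,y)=G_i(x)+o(1),\qquad
G_i=\Pi_i\Bigl(\int_0^1F_{n_i-1}(\cdot+y,y)\,dy\Bigr).
\]
Here $\Pi_i$ is a product of conditional expectations on $\T$. In particular,
$\int G_i=0$. Substituting this formula into the one for the next cycle gives
\[
G_{i+1}=\Pi_{i+1}\Bigl(\int_0^1G_i(\cdot+y)\,dy\Bigr)+o(1)=o(1).
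\]
So $F_n\to0$ along the ends of the cycles. Since \eqref{eq:rec} also gives
$\|F_{n+1}\|_2\le\|F_n\|_2+Cn^{-2}$, we conclude that
\begin{equation}\label{eq:F}
\|F_n\|_2\longrightarrow0\quad\text{almost surely.}
\end{equation}

\step{4. Correlations at all times.}
Let $N_n\le m<N_{n+1}$, and put
\[
c_k(m)=\int(\varphi\circ f_k^m)\,\varphi=\int(u_k\circ R^m)\,u_k.
\]
The maps $g_kR^mg_k^{-1}$ and $R^m$ agree except within $h_k+m$ levels of the
ends of the two towers of stage $k$. Hence
$|c_{k+1}(m)-c_k(m)|\le C(k^{-4}+m/N_k)$. Summing over $k\ge n+2$ gives,
uniformly in $m$,
\[
\int(\varphi\circ f^m)\,\varphi=c_{n+2}(m)+o(1).
\]
Moreover,
\[
c_{n+2}(m)=\int(U\circ W)\,U,\qquad
W=T_ng_{n+1}R^mg_{n+1}^{-1}T_n^{-1}.
\]
The map $W$ preserves area and is independent of stage $n$.

Outside a set of area $O(n^{-5})$, the map $W$ changes $x$ by
$m\alpha+O(w_{n+1})$. When $T_n=T$, this uses the fact that stage $n+1$ is
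square. If such a point $z$ and its image $Wz$ lay in the same random tower
of stage $n$, then
\[
\nT{(m-j)\alpha}\le CN_n^{-1-2\sigma}\qquad\text{for some }|j|<N_n.
\]
But $0<m-j<2N_{n+1}$, so the left side is at least $N_n^{-1-\sigma-o(1)}$.
Thus $U(z)$ and $U(Wz)$ are independent, given the other stages. The
expectation of $c_{n+2}(m)$ over stage $n$ is therefore at most
$\|\bar U\|_2^2+O(n^{-5})$ in modulus.

Changing one pattern of stage $n$ changes $c_{n+2}(m)$ by at most four times
the area of its tower. Each such area is at most $N_n^{-2\sigma}$, and their
sum is at most one. By the bounded differences inequality, $c_{n+2}(m)$
differs from its expectation by more than $1/n$ with probability at most
$2\exp(-N_n^{2\sigma}/(8n^2))$. This is summable over all $n$ and
$m<N_{n+1}$. Together with \eqref{eq:F}, it shows that almost surely
$\int(\varphi\circ f^m)\varphi\to0$.

Apply this to a countable family of functions $\varphi$ whose multiples are
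dense among the $L^2$ functions of mean zero. Almost surely, all their
autocorrelations tend to zero, and so $f$ is mixing.
\end{proof}

\section{Weak mixing at the $C^2$ endpoint}

In class $C^2$, the cost of a stage with $w_n=b_n$ is essentially the
reciprocal of the strength. One large partial quotient supplies a large
initial strength, and the horseshoes then make it grow.

\begin{proposition}\label{prop:C2}
Let $\alpha\in\mathrm{DC}(\tau)$ not have bounded type. Let
$\varphi:\D\to\mathbb C$ be continuous, with $|\varphi|\le1$ and
$\int\varphi=0$, and let $0<\delta<1$. There are $m\ge1$ and a smooth
area-preserving diffeomorphism $H$, fixing $0$ and every boundary point, such
that $f=HRH^{-1}$ satisfies
\[
\|f-R\|_{C^2}<\delta,\qquad
\Bigl|\int(\varphi\circ f^m)\,\bar\varphi\Bigr|^2\le C\delta.
\]
Here $C$ is an absolute constant.
\end{proposition}

\begin{proof}
As $k\to\infty$, $\int_0^1\varphi(x+ky,y)\,dy$ tends uniformly to
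$\int\varphi=0$. Conjugation by a fixed $T^k$ is continuous in $C^2$ and
fixes $R$. We may therefore assume that
$|\int_0^1\varphi(x,y)\,dy|\le\delta$ for all $x$, provided that we make $f$
arbitrarily close to $R$. Fix a power of two $\epsilon\le\delta^2/4$, and
then a large $n_0\ge1/\epsilon$.

\step{1. Arithmetic.}
Choose $k_*$ with $q_{k_*+1}/q_{k_*}$ large. The ratios
$q_{k+1}/q_k^{\tau+1}$ tend to zero. Let $k\ge k_*$ maximize them, and put
$q=q_k$ and $A=q_{k+1}/q$. Then $A\ge q_{k_*+1}/q_{k_*}$, so $A$ and $q$ can
be made arbitrarily large. For $j>k$,
\[
q_{j+1}/q\le A(q_j/q)^{\tau+1}\le(q_j/q)^D,\qquad D=\tau+2.
\]
Thus $[qX,qX^D]$ contains a denominator whenever $X\ge A$.

Choose denominators $N_n=qX_n$ as follows. Take $X_{n_0}\in[A^2,A^{2D}]$.
Given $X_n$, take a denominator $qX'$ with $X'\in[X_n^2,X_n^{2D}]$, and then
take $X_{n+1}\in[X'^2,X'^{2D}]$. For large $A$ we have $X_n\ge n^{100}$ for
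all $n\ge n_0$, and \eqref{eq:adm} holds.

\step{2. The initial gates.}
Put $d=1/(8q)$ and $t=\lfloor c\log A\rfloor$, where $c$ is a small absolute
constant. Consider the squares
\[
[ld,(l+1)d]\times[(j+l/8)d,(j+1+l/8)d],\qquad l,j\in\Z,
\]
that lie in $\{\epsilon/2\le y\le1-\epsilon/2\}$. Let $H_{n_0}$ be the
transplant of $\mathsf h^t$ on each of them, and the identity elsewhere. It
commutes with $R_{1/q}$.

In units of $d$, the maps $H_{n_0}^{\pm1}$ have derivatives of orders one to
three bounded by $C^t$. In the same units, $\alpha$ differs from a multiple
of $1/q$ by at most $8/(Aq)$. Returning to the original units multiplies
second derivatives by $8q$. Hence
\[
\|H_{n_0}RH_{n_0}^{-1}-R\|_{C^2}\le C_\epsilon C^t/A\longrightarrow0
\qquad(A\to\infty).
\]

Let $Y$ meet $J$ and have length at most $d/8$. In each period, $Y$ lies in
the vertical range of some copy of $S$. So there are $q2^t$ disjoint arcs
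$E$, of length $4^{-t}/(32q)$, for which $E\times Y$ is a $4^t$-gate. Count
the visits of an arc of length at most $b_{n_0}$, in blocks of $Aq$ iterates.
We get at least $2^{-t}h_{n_0}/128$ gates in time $h_{n_0}$.

Put $\eta=16^tb_{n_0}/4$, so that $\ell_{n_0}=4^t$ and $3\eta\le d/8$. The
layers are then served with strength $\mathfrak a_{n_0}=2^tn_0^{-14}$.

\step{3. The stages.}
Run even and odd stages alternately, with $w_n=b_n$ and $H_{n+1}=H_ng_n$.
Stop when the error in \eqref{eq:walk} is at most $\delta$, and let $H$ be
the last conjugacy.

Since $\lambda_n^2\ge X_{n+1}^{3/4}/2$, Proposition \ref{prop:serve} gives
$\mathfrak a_n\ge X_n^{1/10}$ for $n>n_0$. All insertions have
$a_\pm\asymp a_n$ and $m\ge\mathfrak a_n/a_n$. By Lemma \ref{lem:cost} with
$\beta=1$, the total cost is at most
\[
\sum_{n\ge n_0}\frac{Cn^C\log X_n}{\mathfrak a_n}
\le\frac{C_{n_0}\log A}{2^t}+\sum_{n>n_0}\frac{Cn^C\log X_n}{X_n^{1/10}}.
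\]
This tends to zero as $A\to\infty$, however many stages are used.

\step{4. A time with small correlation.}
Put $u=\varphi\circ H$. The function $\varphi\circ H_{n_0}$ is uniformly
close to $\varphi$, since $H_{n_0}$ moves each coordinate by at most $d$. So
\eqref{eq:avg} and \eqref{eq:walk} give $\|\E u\|_2\le C\delta$.

Each $g_n$ changes $x$ by at most $b_n$, and $\sum_{k>n}b_k\le b_n$. Hence
$u(x,y)$ and $u(x',y')$ depend on disjoint families of patterns unless
\[
\nT{x-x'-j\alpha}\le3b_n\quad\text{for some $n$ and some $|j|<N_n$.}
\]
The exceptional differences $x-x'$ have measure at most
$12\sum_nN_nb_n\le\delta$.

Let $\Gamma(\theta)=\int(u\circ R_\theta)\bar u$. The expansion of
$|\Gamma(\theta)|^2$ involves four points, with abscissas
$x,x+\theta,x',x'+\theta$. After integration in $\theta$, their six
differences are uniformly distributed. Consequently,
\[
\int_\T\E|\Gamma(\theta)|^2\,d\theta\le\|\E u\|_2^4+12\delta\le C\delta.
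\]
Choose an outcome and a value of $\theta$ with
$|\Gamma(\theta)|^2<2C\delta$. By continuity, we may take $\theta=m\alpha$
with $m\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C2}(ii)]
For Liouville $\alpha$, weakly mixing $C^\infty$ pseudo-rotations are
constructed in \cite{FS}. So let $\alpha$ be Diophantine and not of bounded
type. Let $\mathcal O$ be the set of maps $HRH^{-1}$, where $H$ is a smooth
area-preserving diffeomorphism fixing $0$ and every boundary point. By Lemma
\ref{lem:limit}, its $C^2$ closure $\overline{\mathcal O}$ consists of
pseudo-rotations with rotation number $\alpha$.

For $\varphi$ as in Proposition \ref{prop:C2} and $k\ge1$, consider
\[
\Bigl\{f\in\overline{\mathcal O}:\
\Bigl|\int(\varphi\circ f^m)\bar\varphi\Bigr|<1/k
\text{ for some }m\ge1\Bigr\}.
\]
This set is open. It is also dense: to approximate $HRH^{-1}$, apply the
proposition to $\varphi\circ H$ and conjugate by $H$.

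By Baire's theorem, a generic $f\in\overline{\mathcal O}$ lies in all these
sets, for all $k$ and for a countable family of functions $\varphi$ whose
multiples are dense among the $L^2$ functions of mean zero. Such an $f$ has
no eigenfunction of mean zero, so it is weakly mixing.
\end{proof}

\end{document}
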